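\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\tr}{\mathrm{trace}}
\newcommand{\hs}{\mathrm{hs}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\gs}{\mathfrak{g}}

\title{Random matrix statistics\\ at polynomial times\\ in Berezin-Toeplitz quantization}
\author{Claude}
\date{Autonomous unpublished manuscript}

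\begin{document}
\maketitle

\begin{abstract}
We study the traces of the powers of a quantized Anosov map of a symplectic torus, for times that grow like a power of the level $k$. The classical map is perturbed once and for all, independently of $k$, by a random Hamiltonian diffeomorphism that is small in any prescribed $\mathcal{C}^r$ norm. We prove that for $C\log k\le n\le k^\delta$ the quantities $\tr(U_k^n)/\sqrt n$ are asymptotically independent standard complex Gaussians, as they are for a random unitary matrix. Hence almost every such map obeys Berry's law for the spectral form factor far beyond the Ehrenfest time, and its eigenphases have the fluctuations predicted by the Bohigas-Giannoni-Schmit conjecture in windows of width $k^{-\alpha}$, for all small $\alpha>0$.
\end{abstract}

\section{Introduction}

\subsection{Preamble}

The subject of this article is the trace of a quantum evolution in the Berezin-Toeplitz scheme, when time is allowed to grow like a power of the level $k\sim 1/\hbar$.

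At a fixed time, the kernel of the evolution concentrates on the graph of the classical map, and its trace is governed by the fixed locus. In \cite{P}, Paoletti let the time move with $k$ in a shrinking neighborhood of a period, and deduced the behavior of the trace from near-graph asymptotics. We also pass from near-graph estimates to traces, but at long times. These are the times that matter for the spectrum, since the traces of the first $n$ powers of a unitary operator describe its eigenphases at resolution $1/n$.

For a generic chaotic system without symmetries, the conjecture of Bohigas, Giannoni and Schmit \cite{BGS} predicts that the eigenphases of the quantization $U_k$ fluctuate like those of a Haar distributed unitary matrix (the CUE). In particular, $|\tr(U_k^n)|^2$ should be equal to $n$ on average, as long as $1\ll n\ll \dim \mathcal{H}_k$, where $\mathcal{H}_k$ is the quantum space. Berry \cite{Be} obtained this law by writing the trace as a sum over periodic orbits and discarding the cross terms in its square. This is the \textit{diagonal approximation}. The obstacle to justifying it appears at the Ehrenfest time, which is of order $\log k$. After that time the number of orbits exceeds every power of $k$, and the semiclassical description of the kernel breaks down.

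We shall prove these predictions up to a polynomial time, for almost every map in a random family of Anosov maps of the torus. The family can be placed in an arbitrarily small $\mathcal{C}^r$ neighborhood of a given map, and it does not depend on $k$. For some $\delta>0$, Theorem \ref{thm:main} gives
\begin{equation}\label{eq:ramp}
\E\,\big|\tr(U_k^n)\big|^2=n\,\big(1+O(k^{-\delta})\big)\qquad (C\log k\le n\le k^\delta),
\end{equation}
and shows that all joint moments of these traces are asymptotically Gaussian. Theorem \ref{thm:individual} then removes the average over the family. For almost every \textit{individual} map, (\ref{eq:ramp}) holds asymptotically with $\E$ replaced by an average over $k$. Moreover, the smoothed number of eigenphases in an arc of length $k^{-\alpha}$ has Gaussian fluctuations of order one, with the CUE variance.

\subsection{The torus and its quantization}

Let $M=\R^{2d}/\Z^{2d}$, $d\ge1$, with its standard symplectic form $\omega$ and complex structure. We write $\dd x$ for the volume, $|x-y|$ for the distance and $\B(x,r)$ for the balls. A \textit{level} will be an even positive integer $k$, and $\hbar=1/(2\pi k)$. The space $\mathcal{H}_k$ of holomorphic sections of the $k$-th power of the quantizing line bundle consists of theta functions, and has dimension $N=k^d$. We denote by $T(f)$ the Toeplitz operator of a function $f$, and we use the normalized Hilbert-Schmidt norm
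$$\|X\|_{\hs}^2=N^{-1}\,\tr(X^*X).$$

We need the following standard facts \cite{BdB}, \cite{Z}, \cite{DJ}. The space $\mathcal{H}_k$ is the image of the Schwartz space of $\R^d$ under a periodization map. This map intertwines the Weyl and Toeplitz quantizations of periodic functions on $\R^{2d}$ with those on $M$.

\begin{enumerate}
\item[(Q1)] The Weyl quantization $\Op$ sends $e^{2\pi i\nu\cdot x}$, $\nu\in\Z^{2d}$, to a unitary operator $W_\nu$. One has $W_\nu W_{\nu'}=e^{\pm i\pi\omega(\nu,\nu')/k}\,W_{\nu+\nu'}$, with a fixed sign, and $W_{k\nu}=\id$. The $W_\nu$ with $\nu\in(-k/2,k/2]^{2d}$ form an orthonormal basis for $\|\cdot\|_{\hs}$.

\item[(Q2)] The coherent state $e_x$ is the periodization of the Gaussian wave packet centered at $x$, and is defined up to a phase. Let $\gs_x$ be the periodization of $(\pi\hbar)^{-d}e^{-|\cdot-x|^2/\hbar}$. Then
$$N\,e_x\otimes e_x^*=\Op(\gs_x),\qquad T(f)=N\int_M f(x)\,e_x\otimes e_x^*\,\dd x=\Op(f*\gs_0).$$
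Taking $f=1$ gives a resolution of the identity. The operator $W_\nu$ translates coherent states by $\nu/k$, rotated by the complex structure. The scalar product of a periodized function with $e_y$ is, up to phases, the sum of its scalar products with the wave packets at the lifts of $y$.

\item[(Q3)] Each $A\in \mathrm{Sp}(2d,\Z)$ has a unitary quantization $M_A$. It satisfies $M_A^*\,\Op(a)\,M_A=\Op(a\circ A)$ and $|\langle M_Ae_x,e_y\rangle|\le C\,e^{-ck|y-Ax|^2}$.
\end{enumerate}

For a Hamiltonian $f=(f_t)_{0\le t\le 1}$, we let $\phi^f$ be its flow at time one. We let $U^f$ be the solution at time one of $i\hbar\,\partial_tU=T(f_t)\,U$ with initial value $\id$. For smooth $f$, this is a quantized flow of the kind studied in \cite{Z}, \cite{P}, \cite{CLF}.

\subsection{Random Anosov maps}\label{sec:model}

We fix an Anosov diffeomorphism $\kappa_0=\phi^f\circ A$, with $f$ smooth and $A\in\mathrm{Sp}(2d,\Z)$. It need not be close to $A$. When $d=1$, every smooth symplectic Anosov map has this form after conjugation by a translation.

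The perturbation is built from the following data.
\begin{itemize}
\item A regularity parameter $s\ge 2d+6$, as large as one wishes.
\item A function $\chi\in\mathcal{C}_0^\infty(\R^{2d})$ with $\chi\ge0$, $\sum_{v\in\Z^{2d}}\chi(x-v)=1$ and $\sum_{v\in\Z^{2d}}v\,\chi(x-v)=x$. For example, one may convolve a product of hat functions with an even mollifier.
\item Independent random variables $\theta_{j,v}$ with a common density $\varrho$, supported in $[-1,1]$ and satisfying $\|\varrho^{(m)}\|_\infty\le C^{m+1}(m!)^2$ for all $m$. For example, $\varrho$ may be a multiple of $\exp(-1/(1-\theta^2))$.
\end{itemize}
For $j\ge j_0$, let $\Lambda_j=2^{-j}\Z^{2d}/\Z^{2d}$ and
$$V_j(x)=2^{-js}\sum_{v\in\Lambda_j}\theta_{j,v}\,\chi\big(2^j(x-v)\big).$$
Our random map and its quantization are
\begin{equation}\label{eq:model}
\begin{split}
\kappa&=\lim_{J\to\infty}\phi^{V_J}\circ\cdots\circ\phi^{V_{j_0}}\circ\kappa_0,\\
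U_k&=\lim_{J\to\infty}e^{-iT(V_J)/\hbar}\cdots e^{-iT(V_{j_0})/\hbar}\,U^f M_A.
\end{split}
\end{equation}
Thus $\kappa=\phi^{\tilde f}\circ A$ and $U_k=U^{\tilde f}M_A$, where $\tilde f$ is the concatenation of $f,V_{j_0},V_{j_0+1},\ldots$. The Hamiltonian $\tilde f$ does not depend on $k$.

For every integer $r<s$ we have $\sum_j\|V_j\|_{\mathcal{C}^r}\le C\,2^{-j_0(s-r)}$. Hence $\kappa$ is of class $\mathcal{C}^{r-1}$, and it is as close as we wish to $\kappa_0$ in that topology when $j_0$ is large. We fix any $j_0$ that is sufficiently large in terms of the other data. In particular, $\kappa$ is always Anosov.

\subsection{Traces and spectral statistics}

Some genericity is needed in (\ref{eq:ramp}). Linear maps have highly degenerate spectra \cite{K}, whereas random matrix statistics are observed numerically for their perturbations \cite{BO}. The cross terms discarded by Berry have been analyzed heuristically in terms of close self-encounters of orbits \cite{SR}, \cite{MHBHA}.

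On the rigorous side, Faure \cite{F} extended the trace formula for Anosov maps to any fixed multiple of the Ehrenfest time. The random matrix variance of smooth eigenvalue counts was established for random hyperbolic surfaces, in the limit of large genus or large degree \cite{R}, \cite{Na}.

The closest result to ours is that of Moy \cite{M}. He proves Gaussian fluctuations with the GOE or GUE variance near an Anosov energy level, for the $\hbar$-dependent random perturbations introduced by Ingremeau and Vogel \cite{IV}. His spectral windows correspond to times at most $c\,|\log\hbar|$, for which distinct periodic orbits are separated at the scale of the perturbation. Each $V_j$ above is a perturbation of the Ingremeau-Vogel type, and the use of its phases to remove cross terms is the mechanism of \cite{M}. To our knowledge, the diagonal approximation had not been justified beyond logarithmic times for any quantized Anosov system.

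We do not reach the scale of the mean level spacing, so the full conjecture is not settled here. The exponent $\delta$ is small and depends on $s$, and our maps have arbitrarily high but finite smoothness.

The proof does not use a sum over periodic orbits. We expand the trace over paths, and decompose it according to the set of random variables on which each term depends \cite{H}. This set records the places that the path has visited. If the path never returns close to itself, the record determines it up to the choice of a starting time, and this produces the factor $n$. The main work is to show that all the remaining paths, with any number of encounters, contribute little in total.

Several ideas have antecedents elsewhere. Orbits are grouped by the places they visit in \cite{KS}, \cite{GO}. Repeating and non-repeating paths are separated in the study of random Schr\"odinger evolutions \cite{EY}. The view of a random environment as a record is used in quantum query complexity \cite{Zh}. Proposition \ref{prop:relax} is a relaxation estimate of the type studied in \cite{FNW}, and Proposition \ref{prop:cluster} plays the role of the hyperbolic dispersion estimate of \cite{AN}.

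The first part of the paper contains the local estimates on the evolution. The second part applies them to traces (Theorem \ref{thm:main}) and to the spectrum of an individual map (Theorem \ref{thm:individual}).

\part{Local estimates}

Throughout, $C$ and $c$ denote positive constants that depend only on the data of \S\ref{sec:model}, unless otherwise stated. In particular they do not depend on the parameter $\epsilon$ introduced below. The threshold above which $K$ counts as large may depend on all fixed parameters.

\section{Near-graph estimates}

\subsection{Preliminaries}

\subsubsection{Scales}

Let $K$ be large. We consider levels $k\in[K,2K]$. Choose $j$ so that $\ell=2^{-j}$ satisfies
$$K^{-1/2}\le \ell^{s-1}<2^{s-1}K^{-1/2}.$$
Then $\ell$ is comparable to a negative power of $K$, and $\ell\ge K^{-1/(4d+10)}$. We call the points of $\Lambda=\Lambda_j$ \textit{sites}, and we write
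$$\theta=(\theta_v)_{v\in\Lambda},\qquad \chi_v(x)=\chi\big((x-v)/\ell\big),\qquad V=\ell^s\sum_v\theta_v\,\chi_v.$$
The map $\psi_\theta=\phi^V$ moves points by $O(K^{-1/2})$.

We freeze the random variables of all the other scales. Until \S\ref{sec:individual}, $\E$ denotes the expectation in $\theta$, or in independent copies of $\theta$. All estimates are uniform in the frozen variables. A cyclic permutation of the factors in (\ref{eq:model}) shows that $U_k$ is conjugate to
\begin{equation}\label{eq:YD}
U(\theta)=Y\,D(\theta),\qquad D(\theta)=e^{-iT(V)/\hbar},\qquad Y=U^{f'}M_A\,U^{f''}.
\end{equation}
Here $f'$ and $f''$ do not depend on $\theta$, and they are bounded in $L^1([0,1];\mathcal{C}^{2d+5})$. The classical map corresponding to $Y$ is $\kappa_*=\phi^{f'}\circ A\circ\phi^{f''}$.

For $0<\epsilon\le 1/30$, set
$$\rho=K^{-1/2+\epsilon},\qquad \rho_1=\ell^{-1/2}\rho,\qquad R=\ell^{1/2}.$$
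Then $\rho\ll\rho_1\ll\ell\ll R$.

\begin{defn}
A quantity is \textit{negligible} if it is $O(\exp(-cK^\epsilon))$, uniformly in all variables. We write $\simeq$ and $\preceq$ for equality and inequality up to a negligible term.
\end{defn}

We shall never consider more than $n\le K^{\epsilon/2}$ time steps. A negligible quantity remains so after multiplication by $K^{Cn}$. We may therefore insert a resolution of the identity at every step, or sum over $K^{Cn}$ terms, and still disregard negligible contributions.

\subsubsection{Hyperbolic data}

Let $\mathcal{U}$ be a small $\mathcal{C}^4$ neighborhood of $\kappa_0$ among the volume preserving diffeomorphisms of $M$. For $j_0$ and $K$ large, it contains $\kappa_*$ and $\kappa_*\circ\psi_\theta$, as well as their compositions with translations of size $O(\ell)$.

We use the exponential mixing of sequential compositions proved in \cite[\S3]{DFGV}, which rests on \cite{GL}. It applies because a volume preserving Anosov map is transitive. In our setting it reads as follows. If $\mathcal{U}$ is small enough and $G=G_g\circ\cdots\circ G_1$ with all $G_i\in\mathcal{U}$, then
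\begin{equation}\label{eq:mix}
\Big|\int a\cdot(a'\circ G)\,\dd x-\int a\,\dd x\int a'\,\dd x\Big|\le C\,e^{-cg}\,\|a\|_{\mathcal{C}^3}\|a'\|_{\mathcal{C}^3}.
\end{equation}

By a \textit{pseudo-orbit} we mean a sequence with $|x_{t+1}-\kappa_*(x_t)|\le\rho$ for all $t$.

\begin{lem}\label{lem:hyp}
If $\mathcal{U}$ and $r_0>0$ are small enough, the following hold.
\begin{enumerate}
\item[(i)] Let two pseudo-orbits stay within $r_0$ of each other. Suppose that they have a common period, or that they are defined on the same finite interval and have the same endpoints. Then they stay within $C\rho$ of each other.
\item[(ii)] Let $G$ be a composition of $g\ge1$ maps in $\mathcal{U}$, and let $x$ be uniformly distributed. Then the law of $G(x)-x$ has density at most $Cg^{2d}$ on $\B(0,r_0/2)$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\kappa_0$ is Anosov, there is $q_0$ such that $\max_\pm|\dd\kappa_0^{\pm q_0}u|\ge4|u|$ for every tangent vector $u$. By continuity, the distances $d_t$ between the two pseudo-orbits satisfy
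$$3\,d_t\le \max(d_{t-q_0},d_{t+q_0})+C\rho.$$
Within $q_0$ steps of a common endpoint we have $d_t\le C\rho$. Taking $t$ where $d_t$ is largest proves (i).

For (ii), suppose that $|G(x)-x|<r_0$, and let $x_t=G_t\circ\cdots\circ G_1(x)$ for $0\le t<g$. Consider the linear map
$$\mathcal{A}:(u_t)_{t\in\Z/g}\longmapsto\big(u_{t+1}-\dd G_{t+1}(x_t)\,u_t\big)_{0\le t<g}.$$
The linear version of the preceding argument gives $\|u\|_\infty\le C\|\mathcal{A}u\|_\infty$. Moreover $|\det\mathcal{A}|=|\det(\dd G(x)-\id)|$.

Thus $x\mapsto y=G(x)-x$ is a proper local diffeomorphism over $\B(0,r_0)$, hence a trivial covering. The density in question is the sum of $|\det\mathcal{A}|^{-1}$ over the sheets. On each sheet the derivatives $\partial x_t/\partial y$ are bounded, because $\mathcal{A}^{-1}$ is bounded. Therefore
$$\big|\partial_y\log|\det\mathcal{A}|\big|=\big|\tr(\mathcal{A}^{-1}\partial_y\mathcal{A})\big|\le Cg.$$
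So the density varies by a bounded factor on balls of radius $r_0/(2g)$. Its integral is at most one, and (ii) follows.
\end{proof}

\subsection{Off-graph decay}

We need a version of the off-graph decay of \cite{P} that is exponential and requires few derivatives. The proof is a standard wave packet argument (compare \cite{T}).

\begin{lem}\label{lem:decay}
If $f$ ranges in a bounded subset of $L^1([0,1];\mathcal{C}^2)$, then
$$|\langle U^fe_x,e_y\rangle|\le C\exp\big(-\sqrt k\,|y-\phi^f(x)|\big).$$
\end{lem}

\begin{proof}
Let $U_{t,\tau}$ and $\phi_{t,\tau}$ be the quantum and classical evolutions from time $\tau$ to time $t$, and let $x_t=\phi_{t,\tau}(x)$. Lift to $\R^{2d}$, and let $l_t$ be the affine Taylor polynomial of $f_t$ at $x_t$. The evolution generated by $T(l_t)$ takes the wave packet at $x$ to a unimodular multiple of the wave packet at $x_t$. Call its periodization $e(t)$.

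We have $|f_t(z)-l_t(z)|\le C\|f_t\|_{\mathcal{C}^2}|z-x_t|^2$. Hence the vector $r(t)=(T(f_t)-i\hbar\partial_t)\,e(t)$ satisfies
$$|\langle r(t),e_z\rangle|\le C\hbar\,\|f_t\|_{\mathcal{C}^2}\,e^{-ck|z-x_t|^2}.$$
By Duhamel's formula,
$$U_{1,\tau}\,e_x=e(1)-\frac i\hbar\int_\tau^1N\int_M\langle r(t),e_z\rangle\,U_{1,t}\,e_z\,\dd z\,\dd t.$$
Let $m(\tau)=\sup_{x,y}|\langle U_{1,\tau}e_x,e_y\rangle|\,e^{\sqrt k|y-\phi_{1,\tau}(x)|}$. Now $|y-x_1|\le|y-\phi_{1,t}(z)|+C|z-x_t|$, and $N\int e^{-ck|z|^2+C\sqrt k|z|}\,\dd z\le C$. It follows that
$$m(\tau)\le C+C\int_\tau^1\|f_t\|_{\mathcal{C}^2}\,m(t)\,\dd t,$$
and Gronwall's inequality completes the proof.
\end{proof}

Combining the Lemma with (Q3), we see that $\langle Ye_x,e_y\rangle$ and $\langle U(\theta)e_x,e_y\rangle$ are negligible for $|y-\kappa_*(x)|>\rho$. Likewise, $\langle e^{-itT(V)/\hbar}e_x,e_y\rangle$ is negligible for $|y-x|\ge\rho$ and $0\le t\le1$.

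\subsection{Egorov's theorem in the Hilbert-Schmidt norm}

Set $\Omega=K^{7/12}$ and $\|a\|_\Omega^2=\sum_\nu|\widehat a(\nu)|^2\,(1+|\nu|/\Omega)^{2d+8}$. This norm is equivalent to $\sum_{|\alpha|\le d+4}\Omega^{-|\alpha|}\|\partial^\alpha a\|_{L^2}$. Hence it grows by a bounded factor under composition with a volume preserving diffeomorphism that is bounded in $\mathcal{C}^{d+4}$.

\begin{lem}\label{lem:egorov}
If $f$ ranges in a bounded subset of $L^1([0,1];\mathcal{C}^{d+5})$, then
\begin{align}
\big|\,\|\Op(a)\|_{\hs}-\|a\|_{L^2}\big|&\le CK^{-1/4}\|a\|_\Omega,\label{eq:isom}\\
\big\|(U^f)^*\,\Op(a)\,U^f-\Op(a\circ\phi^f)\big\|_{\hs}&\le CK^{-1/4}\|a\|_\Omega.\label{eq:egorov}
\end{align}
\end{lem}

\begin{proof}
Since $W_{\nu+k\nu'}=\pm W_\nu$, the Cauchy-Schwarz inequality in $\nu'$ gives
\begin{equation}\label{eq:alias}
\|\Op(a)\|^2_{\hs}\le C\sum_\nu|\widehat a(\nu)|^2\,(1+|\nu|/k)^{2d+2}.
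\end{equation}
The map $\Op$ is isometric on the frequencies $|\nu|<k/2$. For the rest of $a$, both norms in (\ref{eq:isom}) are at most $C(\Omega/k)^{d+4}\|a\|_\Omega$. This proves (\ref{eq:isom}).

By (Q1) and the identity $T(e^{2\pi i\nu\cdot x})=e^{-\pi^2\hbar|\nu|^2}W_\nu$, we have
$$\frac i\hbar\,[T(h),\Op(a)]-\Op(\{h,a\})=\sum_\nu\widehat h(\nu)\,W_\nu\sum_{\nu'}c(\nu,\nu')\,\widehat a(\nu')\,W_{\nu'},$$
where $|c(\nu,\nu')|\le C|\nu|^3\,(k^{-2}|\nu'|^3+k^{-1}|\nu'|)$. Apply (\ref{eq:alias}) to the inner sum, and use $\sum|\nu|^3|\widehat h(\nu)|\le C\|h\|_{\mathcal{C}^{d+4}}$. The left hand side then has norm at most
$$C\,(k^{-2}\Omega^3+k^{-1}\Omega)\,\|h\|_{\mathcal{C}^{d+4}}\|a\|_\Omega\le CK^{-1/4}\,\|h\|_{\mathcal{C}^{d+4}}\|a\|_\Omega.$$
Integrating the derivative of $U_{t,0}^*\,\Op(a\circ\phi_{1,t})\,U_{t,0}$ gives (\ref{eq:egorov}).
\end{proof}

\section{The dependence on the random parameters}

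\subsection{Oscillation}

Let $\Lambda(x)$ be the set of sites within $C_0\ell$ of $x$. We take $C_0$ so large that $\Lambda(x)$ contains every $v$ for which the support of $\chi_v$ meets $\B(x,\rho)$. Choose $v(x)\in\Lambda(x)$ with $\chi_{v(x)}(x)\ge c$. Put $\lambda=\ell^s/\hbar$, which is comparable to $K^{1/2}\ell$, and define
\begin{equation}\label{eq:ux}
\begin{split}
u_x(\theta)&=\exp\Big(-i\lambda\sum_v\theta_v\,\chi_v(x)\Big)\,\exp\Big(-i\sum_v\theta_v\,H_{x,v}\Big)\,e_x,\\
H_{x,v}&=\lambda\,T\big((\chi_v-\chi_v(x))\,\mathbf{1}_{\B(x,\rho)}\big).
\end{split}
\end{equation}
This vector depends only on the $\theta_v$ with $v\in\Lambda(x)$. It equals $e^{-iT(\widetilde V)/\hbar}e_x$, where $\widetilde V=V$ on $\B(x,\rho)$ and $\widetilde V=V(x)$ elsewhere. By off-graph decay, $T(V-\widetilde V)\,e^{-itT(V)/\hbar}e_x$ is negligible for $0\le t\le1$. Duhamel's formula therefore gives
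\begin{equation}\label{eq:Du}
D(\theta)\,e_x\simeq u_x(\theta).
\end{equation}

The $H_{x,v}$ are self-adjoint, with norm at most $C\lambda\rho/\ell\le CK^\epsilon$. Hence the $m$-th derivative in $\theta_v$ of the second exponential in (\ref{eq:ux}) has norm at most $(CK^\epsilon)^m$. All the fast oscillation is in the first exponential.

We shall exploit this through the following estimate. Suppose that $|F^{(m)}|\le\tau^m$ on $[-1,1]$ for all $m\ge0$. Then
\begin{equation}\label{eq:osc}
\Big|\int e^{-i\xi t}F(t)\,\varrho(t)\,\dd t\Big|\le C\,e^{-c\sqrt{|\xi|}}\qquad\text{for }|\xi|\ge4\tau.
\end{equation}
Indeed, $m$ integrations by parts give the bound $C\,\big((\tau+Cm^2)/|\xi|\big)^m$, and we take $m=\lfloor c\sqrt{|\xi|}\rfloor$.

\begin{lem}\label{lem:decoh}
Let $u_x$ and $u'_y$ be the vectors (\ref{eq:ux}) at levels $k$ and $k'$. Then $\E\big[u_x\otimes\overline{u'_y}\big]$ is negligible in each of the following cases:
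\begin{enumerate}
\item[(i)] $k=k'$ and $|x-y|\ge K^\epsilon\rho$;
\item[(ii)] $|k-k'|\ge K^{3/4}$.
\end{enumerate}
\end{lem}

\begin{proof}
By (\ref{eq:osc}), it is enough to find a site $v$ with $|\lambda\chi_v(x)-\lambda'\chi_v(y)|\ge cK^{2\epsilon}$.

In case (i), if $|x-y|>2C_0\ell$ we take $v=v(x)$. Otherwise we use, in a local chart, the identity $x-y=\sum_v(v-x)(\chi_v(x)-\chi_v(y))$. It has a bounded number of nonzero terms, so some $v$ satisfies $|\chi_v(x)-\chi_v(y)|\ge c|x-y|/\ell$.

In case (ii), the sum $\sum_v(\lambda\chi_v(x)-\lambda'\chi_v(y))=\lambda-\lambda'$ has a bounded number of nonzero terms. Its modulus is at least $K^{1/4}\ell\ge K^{2\epsilon}$.
\end{proof}

\subsection{Relaxation}

Set $\Phi(X)=\E\,[U(\theta)^*X\,U(\theta)]$. This map preserves the trace and the identity, and it is a contraction for $\|\cdot\|_{\hs}$. Its powers describe an auxiliary evolution in which $\theta$ is drawn afresh at each step.

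\begin{prop}\label{prop:relax}
Let $m_1=\lceil C_1\log K\rceil$, with $C_1$ sufficiently large. Then for all $g\ge m_1$,
$$\big\|\Phi^g(X)-N^{-1}\tr(X)\,\id\big\|_{\hs}\le N^{-3}\,\|X\|_{\hs}.$$
\end{prop}

\begin{proof}
The statement does not involve $\epsilon$, so we take $\epsilon=1/30$. Let $X$ be traceless with $\|X\|_{\hs}=1$, and let $X_t=\Phi^t(X)$.

For $t\ge1$, Lemma \ref{lem:decoh} and (\ref{eq:Du}) show that $\langle X_te_x,e_y\rangle$ is negligible when $|x-y|\ge K^{-13/30}$. On the other hand, a basis element $W_\nu$ with $|\nu|>\Omega$ moves coherent states by at least $K^{-5/12}/2$. Computing $\tr(W_\nu^*X_t)$ with coherent states, we find that it is negligible. Hence $X_t\simeq\Op(a_t)$, where $a_t$ is a trigonometric polynomial with frequencies $|\nu|\le\Omega$, mean zero, and $\|a_t\|_{L^2}\le1$.

Let $\mathcal{L}a=\E\,[a\circ\kappa_*\circ\psi_\theta]$. By Lemma \ref{lem:egorov} and (Q3), $\|a_{t+1}-\mathcal{L}a_t\|_{L^2}\le CK^{-1/4}$. Since $\mathcal{L}$ is a contraction of $L^2$, these errors add up. Using (\ref{eq:mix}), we get
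$$\|a_{g+1}\|_{L^2}^2\le|\langle\mathcal{L}^ga_1,a_{g+1}\rangle|+CgK^{-1/4}\le C\,e^{-cg}\,\Omega^{2d+6}+CgK^{-1/4}.$$
If $g$ is a large multiple of $\log K$, it follows that $\Phi^{g+1}$ has norm at most $K^{-1/10}$ on traceless operators. Iterating $31d$ times proves the claim.
\end{proof}

\begin{cor}\label{cor:gap}
Let $\mathcal{W}$ be a product of $g\ge m_1$ independent copies of $U(\theta)$. For fixed operators $X$ and $X'$,
$$\E\,|\tr(\mathcal{W}X)|^2=\big(1+O(N^{-1})\big)\|X\|_{\hs}^2,\qquad \E\,\|X\mathcal{W}X'\|_{\hs}^2\le2\,\|X\|_{\hs}^2\|X'\|_{\hs}^2.$$
\end{cor}

\begin{proof}
The first expectation is the trace of the linear map $Z\mapsto X^*\Phi^g(Z)X$. The map $Z\mapsto X^*ZX$ has trace norm $(\tr|X|)^2\le N^2\|X\|^2_{\hs}$, so the Proposition gives the first claim. The second expectation is $\langle\Phi^g(X^*X),X'X'^*\rangle_{\hs}$, and we use $\|X^*X\|_{\hs}\le N^{1/2}\|X\|^2_{\hs}$, and likewise for $X'$.
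\end{proof}

\subsection{Cells and blocks}

Let $\E_v$ denote integration in $\theta_v$. For $S\subseteq\Lambda$, put
$$Q_S=\prod_{v\in S}(1-\E_v)\prod_{v\notin S}\E_v.$$
These are mutually orthogonal projections in $L^2$ of the parameter space, and their sum is the identity. A function in the range of $Q_S$ depends only on $(\theta_v)_{v\in S}$. In the supremum norm, $Q_S$ has norm at most $2^{|S|}$.

\begin{defn}
A \textit{cell} is a nonempty subset of some $\Lambda(x)$. For each cell $S$ we choose a point $x_S\in S$, and we set $D_S=Q_SD$.
\end{defn}

Cells have bounded cardinality, and only a bounded number of them lie within $C\ell$ of a given point. By (\ref{eq:Du}), $D_Se_x\simeq Q_Su_x$, which vanishes unless $S\subseteq\Lambda(x)$. Also, $\E u_x$ is negligible, by (\ref{eq:osc}) in the variable $\theta_{v(x)}$. Therefore
\begin{equation}\label{eq:cells}
D(\theta)\simeq\sum_{S\text{ cell}}D_S(\theta).
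\end{equation}
The operators $D_S$ and $YD_S$ inherit the off-graph decay of $D$ and $YD$.

We shall compare quantum and classical evolutions only over short stretches of time. Let $m_0=\lfloor c_0\log(1/\ell)\rfloor$. We take $c_0>0$ so small that each of the finitely many quantities of the form $C^{m_0}$ below is at most $\ell^{-1/4}$. We increase $C_1$ so that $m_1\ge8m_0$. The ratio $m_1/m_0$ is bounded independently of $K$ and $\epsilon$.

Consider a \textit{block} of $m$ consecutive times, $1\le m\le2m_0$, with arbitrary fixed parameters $\theta^1,\ldots,\theta^m\in[-1,1]^\Lambda$ and a cell $S$. We attach to it the operator and the map
$$X_S=U(\theta^m)\cdots U(\theta^2)\,YD_S(\theta^1),\qquad G=(\kappa_*\psi_{\theta^m})\circ\cdots\circ(\kappa_*\psi_{\theta^2})\circ\kappa_*.$$
Fix a smooth even probability density on $\R^{2d}$ that is supported in $\B(0,3)$ and positive on the closure of $\B(0,2)$. Let $\mu$ be the average of its rescalings by $\rho$ and by $\rho_1$. Define
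\begin{equation}\label{eq:transition}
\pp(x,y)=\int_M\mu(z-x)\,\mu\big(y-G(z)\big)\,\dd z.
\end{equation}
This is the transition density of the map $G$, preceded and followed by independent random translations of law $\mu$. Finally, let $\mathbf{1}_S$ be the indicator function of $\B(x_S,2C_0\ell)$.

\begin{lem}\label{lem:block}
We have $N\,|\langle X_Se_x,e_y\rangle|^2\preceq K^{C\epsilon}\,\mathbf{1}_S(x)\,\pp(x,y)$.
\end{lem}

\begin{proof}
Write $X_S=Y'D_S$. The left hand side is negligible unless $\mathbf{1}_S(x)=1$ and $|y-G(x)|\le C^{m_0}\rho$, so we assume both. Insert a resolution of the identity between $Y'$ and $D_S$. Since $N\rho^{2d}\le CK^{2d\epsilon}$, it is enough to bound $N|\langle Y'e_{x'},e_y\rangle|^2$ for $|x'-x|\le\rho$.

We have $\|\gs_y\|_\Omega^2\le CN$. Apply (\ref{eq:egorov}) at each step, and then the polarized form of (\ref{eq:isom}). This gives
\begin{align*}
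N|\langle Y'e_{x'},e_y\rangle|^2&=\big\langle Y'^*\,\Op(\gs_y)\,Y',\Op(\gs_{x'})\big\rangle_{\hs}\\
&=\int\gs_y\big(G(z)\big)\,\gs_{x'}(z)\,\dd z+O\big(C^{m_0}K^{-1/4}N\big).
\end{align*}
Now $\gs_{x'}(z)\preceq CK^{2d\epsilon}\mu(z-x)$, and likewise for $\gs_y$. So the integral satisfies the required bound.

For the remainder, note that $|y-G(z)|\le\rho_1$ whenever $|z-x|\le3\rho$. Hence $\pp(x,y)\ge c\,\rho_1^{-2d}\ge c\,K^{-2d\epsilon}\ell^dN$. Since $C^{m_0}K^{-1/4}\le\ell^{-1/4}K^{-1/4}\le\ell^d$, the remainder satisfies the bound as well.
\end{proof}

\begin{prop}\label{prop:cluster}
Consider $q$ consecutive blocks of total length at most $K^{\epsilon/2}$, with arbitrary fixed parameters. Let $w=(S_1,\ldots,S_q)$ be their cells, $\pp_1,\ldots,\pp_q$ their transition densities, and $X_w$ the time ordered product of their operators. Then
\begin{equation}\label{eq:cluster}
\|X_w\|_{\hs}^2\preceq K^{C\epsilon q}\int_{M^{q+1}}\prod_{i=1}^q\mathbf{1}_{S_i}(x_i)\,\pp_i(x_i,x_{i+1})\,\dd x_1\cdots\dd x_{q+1}.
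\end{equation}
The same bound holds for $|\tr(X_w)|^2$, with $x_{q+1}=x_1$ and integration over $M^q$.
\end{prop}

\begin{proof}
We have $\|X_w\|^2_{\hs}=N\iint|\langle X_we_{x_1},e_{x_{q+1}}\rangle|^2\,\dd x_1\,\dd x_{q+1}$, and
$$\langle X_we_{x_1},e_{x_{q+1}}\rangle=N^{q-1}\int\prod_{i=1}^q\langle X_{S_i}e_{x_i},e_{x_{i+1}}\rangle\,\dd x_2\cdots\dd x_q.$$
The integrand is negligible unless all $\mathbf{1}_{S_i}(x_i)=1$ and some pseudo-orbit passes through the $x_i$ at the boundaries of the blocks. Two such pseudo-orbits stay within $C^{m_0}\ell\le r_0$ of each other. By Lemma \ref{lem:hyp}(i), for fixed $x_1$ and $x_{q+1}$ we may therefore restrict the integration to a set of volume at most $(C\rho^{2d})^{q-1}$. The Cauchy-Schwarz inequality gives
$$\|X_w\|^2_{\hs}\preceq(CN\rho^{2d})^{q-1}\int_{M^{q+1}}\prod_{i=1}^qN\,|\langle X_{S_i}e_{x_i},e_{x_{i+1}}\rangle|^2,$$
and we apply Lemma \ref{lem:block}.

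The trace is $N^q$ times the integral of the same product over $M^q$, with $x_{q+1}=x_1$. The periodic case of Lemma \ref{lem:hyp}(i) restricts this integral to a set of volume at most $(C\rho^{2d})^q$, and we conclude in the same way.
\end{proof}

\part{Trace asymptotics}

Proposition \ref{prop:cluster} holds for any parameters, but it loses a factor $K^{C\epsilon}$ for each block. Corollary \ref{cor:gap} loses only a bounded factor over an arbitrarily long stretch, but it requires independent parameters. We shall use the former near the encounters of a path, and the latter in between.

\section{Traces at polynomial times}

\subsection{Preliminaries}

\subsubsection{Words}

The constants $\epsilon$, $\delta\le\epsilon/4$ and $C_2\ge2C_1$ will be fixed in Proposition \ref{prop:encounters}. Let $p\ge1$ be an integer, and let $\bar n=pK^\delta$. Let $\mathcal{K}\subset[K,2K]$ consist of one level, or of two levels that differ by at least $K^{3/4}$.

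A \textit{monomial} $\mm$ is an unordered list of at most $p$ pairs $(k_i,n_i)$, with
\begin{equation}\label{eq:range}
k_i\in\mathcal{K},\qquad C_2\log K\le n_i\le K^\delta.
\end{equation}
We set $n_\mm=\prod_in_i$ and $Z_\mm=\prod_i\tr(U_{k_i}^{n_i})$.

The \textit{times} of $\mm$ form the disjoint union $\TT_\mm$ of the cycles $\Z/n_i$. Each time $t$ contributes a factor $YD(\theta)$ to one of the traces. We shall sometimes give each time its own parameter $\theta^t$. Unless we say so, $\theta^t=\theta$ for all $t$. Once and for all, we cut each cycle $\Z/n$ into blocks with lengths between $m_0$ and $2m_0$. The first time of a block $B$ is denoted by $t_B$.

\begin{defn}
A \textit{word} $w$ assigns a cell $S_B$ to each block $B$. We obtain $Z_w$ from $Z_\mm$ by replacing $D$ with $D_{S_B}$ at each time $t_B$. For $t\in B$, put $z_t=\kappa_*^{t-t_B}(x_{S_B})$. Two distinct times $t,t'\in\TT_\mm$ \textit{meet} if $|z_t-z_{t'}|\le10R$. We let $I(w)$ be the set of blocks containing a time that meets another time.
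\end{defn}

\subsubsection{The cost of encounters}

\begin{prop}\label{prop:encounters}
There are $\sigma\in(0,1]$, $\epsilon\in(0,1/30]$, $\delta\in(0,\min(\epsilon/4,\sigma/40)]$ and $C_2$, all independent of $p$, such that the following holds for large $K$. Let $I$ be a set of $b\ge1$ blocks of a monomial. Give the times in these blocks parameters with any joint law on $[-1,1]^\Lambda$. Give the other times copies of $\theta$ that are independent of each other and of the former. Then
$$\sum_{w:\,I(w)=I}\E\,|Z_w|^2\le K^{-\sigma b}.$$
\end{prop}

\begin{proof}
Let $\Delta\ge2$ bound the number of blocks of a cycle that come within time $6m_1$ of a given block. It can be chosen independently of $K$ and $\epsilon$.

\textit{Step 1: removal of the long gaps.} A \textit{gap} is a maximal run of blocks outside $I$ whose total length is at least $m_1$. It may be a whole cycle. There are at most $b+p$ gaps. We remove them, and we cut open each cycle without gaps at the boundary of a block. The remaining intervals will be called \textit{clusters}. Together they contain at most $\Delta b$ blocks.

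We enlarge the sum to all words with the following property:
\begin{itemize}
\item[($*$)] each block of $I$ contains a time that meets a time in a block of $I$.
\end{itemize}
This property involves only the cells of the blocks in $I$. Different choices of cells in the gaps give orthogonal terms, since the parameters there are independent. By (\ref{eq:cells}), summing over these cells turns each gap into a product $\mathcal{W}$ as in Corollary \ref{cor:gap}.

Now condition on the parameters in the clusters. A cycle with gaps contributes a trace $\tr(\mathcal{W}_1X_1\cdots\mathcal{W}_rX_r)$. By the Corollary, its mean square is at most $2^r\prod_i\|X_i\|_{\hs}^2$.

For a cycle without gaps we use $|\tr X|^2\le N^2\|X\|_{\hs}^2$. Such a cycle contains $b_i\ge n_i/(2m_1)$ blocks of $I$. If $C_2$ is large in terms of $\epsilon$, then $N^2\le K^{\epsilon b_i}$.

Altogether, the sum to be estimated is
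\begin{equation}\label{eq:step1}
\preceq K^{3\epsilon b}\,\sup\ \sum_{w\text{ with }(*)}\ \prod_{\text{clusters}}\|X_w\|^2_{\hs}.
\end{equation}
Here $w$ assigns cells only to the blocks of the clusters, and the supremum is over the parameters at their times.

\textit{Step 2: a classical random orbit.} Fix those parameters. On each cluster, independently, start at a uniformly distributed point and run the random evolution (\ref{eq:transition}) block after block. Let $y_t$ be the position at time $t$. Each single step is a map in $\mathcal{U}$.

We apply (\ref{eq:cluster}) to each cluster. For a given orbit, there are at most $C^{\Delta b}$ words with $\mathbf{1}_{S_B}(y_{t_B})=1$ for all $B$. For each of them $|y_t-z_t|\le C^{m_0}\ell\le R$. Hence (\ref{eq:step1}) is $\preceq K^{C\epsilon\Delta b}$ times the probability of the following event: for each $B\in I$ there are distinct times $\tau_B\in B$ and $\tau_B'$, the latter also in a block of $I$, such that
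\begin{equation}\label{eq:pairs}
|y_{\tau_B}-y_{\tau_B'}|\le12R.
\end{equation}
There are at most $\bar n^{2b}$ choices for these pairs of times, and we fix one. We measure distances between times along the clusters, with different clusters infinitely far apart.

We shall use the following property.
\begin{itemize}
\item[($**$)] Condition on the other clusters, and on the orbit up to time $t-m_1$ in the cluster of $t$. Then $y_t$ has density at most $2$.
\end{itemize}
If $t-m_1$ precedes the cluster, then $y_t$ is uniform. Otherwise, consider the first and the last random translation between the times $t-m_1$ and $t$. They are separated by at least $m_1/2$ steps. Condition on the intermediate translations and apply (\ref{eq:mix}). The density just after the last translation is then at most $1+Ce^{-cm_1}\|\mu\|^2_{\mathcal{C}^3}$. Since $\|\mu\|_{\mathcal{C}^3}\le CK^{d+3/2}$, this is at most $2$ for $C_1$ large, independently of $\epsilon$. The remaining steps preserve the volume, so ($**$) holds.

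\textit{Step 3: short encounters.} Suppose that at least $b/2$ of the pairs $(\tau_B,\tau'_B)$ are at distance less than $2m_1$. Among them we can select at least $b/(2\Delta)$ whose times $\tau_B$ are mutually at least $6m_1$ apart.

Let $t<t'$ be a selected pair. The earlier selected pairs in its cluster lie before $t-m_1$. Moreover $y_{t'}=G(y_t)$, where $G$ is a composition of fewer than $2m_1$ maps in $\mathcal{U}$ and is independent of the orbit up to time $t$. By ($**$) and Lemma \ref{lem:hyp}(ii), the conditional probability of (\ref{eq:pairs}) for this pair is at most $C(m_1R)^{2d}\le R$. So the probability of our event is at most $R^{b/(2\Delta)}$.

\textit{Step 4: long encounters.} Otherwise at least $b/2$ pairs are at distance at least $2m_1$. For each of them, join $B$ to the block of $\tau'_B$. The resulting graph has at least $b/2$ non-isolated vertices, so it contains a forest with at least $b/4$ edges.

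Call two blocks \textit{near} if their first times are at distance less than $m_1$. The two ends of an edge are not near. Select each block independently with probability $1/\Delta$, and retain it if no other selected block is near it. Both ends of a given edge are retained with probability at least $\Delta^{-2}(1-1/\Delta)^{2\Delta}\ge1/(16\Delta^2)$. Hence there is a subforest with $e\ge b/(64\Delta^2)$ edges and at most $2e$ vertices, no two of which are near.

By ($**$), the positions $y_{t_B}$ at these vertices have joint density at most $4^e$. Each edge imposes a condition
$$\big|\kappa_*^{i}(y_{t_B})-\kappa_*^{i'}(y_{t_{B'}})\big|\le14R,$$
with fixed $i$ and $i'$. Given the position at one end, the position at the other end is confined to a set of volume $CR^{2d}$. Integrating leaf by leaf bounds the probability by $(CR^{2d})^e\le R^e$.

\textit{Conclusion.} In both cases the original sum is
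$$\preceq\big(K^{C\epsilon\Delta}\,\bar n^2\,R^{1/(64\Delta^2)}\big)^b.$$
First choose $\sigma$ so that $R^{1/(64\Delta^2)}\le K^{-2\sigma}$ for large $K$. Next choose $\epsilon$ so that $C\epsilon\Delta\le\sigma/2$. Finally choose $C_2$ as in Step 1, and $\delta=\min(\epsilon/4,\sigma/40)$. The negligible term is absorbed, because $b\le\bar n\le K^{\epsilon/2}$.
\end{proof}

\subsubsection{Paths and their records}

\begin{defn}
Given a word $w$, the times in the blocks outside $I(w)$ are called \textit{free}. A \textit{path} $\gamma$ consists of a word $w$ and a cell for every free time that does not already have one. We set $b(\gamma)=|I(w)|$. We obtain $Z_\gamma$ from $Z_\mm$ by replacing $D$ with $D_{S_t}$ at each time $t$ that carries a cell $S_t$. A pseudo-orbit $x=(x_t)_{t\in\TT_\mm}$ \textit{follows} $\gamma$ if $S_t\subseteq\Lambda(x_t)$ at all these times.
\end{defn}

By (\ref{eq:cells}), $Z_\mm\simeq\sum_\gamma Z_\gamma$. Insert a resolution of the identity at every time. By (\ref{eq:Du}) and off-graph decay,
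\begin{equation}\label{eq:pathint}
Z_\gamma\simeq\int_{x\text{ follows }\gamma}\ \prod_{t\in\TT_\mm}N_t\,\big\langle Y\,Q_t\,u_{x_t},\,e_{x_{t+1}}\big\rangle\,\dd x.
\end{equation}
Here each factor is taken at the level of its cycle, and $N_t$ is the corresponding dimension. The operator $Q_t$ is $Q_{S_t}$ if $t$ carries a cell, and the identity otherwise.

If $x$ follows $\gamma$, then $\Lambda(x_t)\subset\B(z_t,R)$ for all $t$. Consequently
\begin{equation}\label{eq:sep}
\mathrm{dist}\big(\Lambda(x_t),\Lambda(x_{t'})\big)\ge8R\qquad\text{if $t$ is free and }t'\ne t.
\end{equation}

\begin{defn}
A set of sites $\Sigma$ is a \textit{record} of $\gamma$ if some pseudo-orbit $x$ following $\gamma$ satisfies
\begin{equation}\label{eq:record}
\{v(x_t):t\in\TT_\mm\}\subseteq\Sigma\subseteq\bigcup_t\Lambda(x_t),
\end{equation}
and $\Sigma\cap\Lambda(x_t)=S_t$ for every free time $t$.
\end{defn}

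The next Lemma says that a visit to a site cannot be erased by other visits. This is where the positivity of $\chi$ is essential. From now on, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ applied to random variables refer to $L^2$ of the parameter space.

\begin{lem}\label{lem:record}
In $L^2$ we have $Z_\gamma\simeq\sum_\Sigma Q_\Sigma Z_\gamma$, where the sum is over the records of $\gamma$.
\end{lem}

\begin{proof}
Fix $x$, and let $J(\theta)$ be the integrand in (\ref{eq:pathint}). It depends only on the variables in $\bigcup_t\Lambda(x_t)$. If $t$ is free, then by (\ref{eq:sep}) the variables in $\Lambda(x_t)$ occur only in the factor of time $t$, which lies in the range of $Q_{S_t}$. Thus $Q_\Sigma J=0$ unless $\Sigma\subseteq\bigcup_t\Lambda(x_t)$ and $\Sigma\cap\Lambda(x_t)=S_t$ for all free $t$. Since $\E_v=\sum_{\Sigma\not\ni v}Q_\Sigma$, it remains to show that $\E_vJ$ is negligible when $v=v(x_{t_0})$ for some time $t_0$.

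As a function of $\theta_v$, each vector $Q_tu_{x_t}$ has the form
$$e^{-i\xi_t\theta_v}F_t(\theta_v)+F'_t,\qquad \xi_t=\lambda_t\,\chi_v(x_t)\ge0.$$
Here $\|F_t^{(m)}\|\le C(CK^\epsilon)^m$ for all $m$. The term $F_t'$ is bounded and independent of $\theta_v$, and it comes from the operator $\E_v$ in $Q_t$. Either term may vanish. At time $t_0$ we have $\xi_{t_0}\ge cK^{1/2}\ell\ge K^{1/3}$, so $F'_{t_0}$ is negligible by (\ref{eq:osc}).

Expand the product over $t$. Up to a negligible error, we obtain at most $2^{\bar n}$ terms $e^{-i\xi\theta_v}F(\theta_v)$. In each of them $\xi\ge\xi_{t_0}$ and $|F^{(m)}|\le K^{C\bar n}(C\bar nK^\epsilon)^m$. By (\ref{eq:osc}), each has a negligible expectation.
\end{proof}

\begin{lem}\label{lem:count}
Let $\Sigma\subseteq\Lambda$ and $b\ge1$. For large $K$,
$$\sum_{(\mm,\gamma)}n_\mm^{-1}\le K^{5\delta b}.$$
The sum is over all monomials $\mm$ and all their paths $\gamma$ that satisfy $b(\gamma)=b$ and have $\Sigma$ as a record.
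\end{lem}

\begin{proof}
We may assume that the sum is not empty. Fix one pseudo-orbit $(y_\tau)$ that satisfies (\ref{eq:record}). It has at most $p$ cycles and $\bar n$ times, so $|\Sigma|\le C\bar n$.

Let $(\mm,\gamma)$ be any pair in the sum, and let $x$ be a pseudo-orbit showing that $\Sigma$ is a record of $\gamma$. Say that $\tau$ \textit{matches} $t$ if $|y_\tau-x_t|\le2C_0\ell$. Every $t$ is matched by some $\tau$, because $v(x_t)\in\Sigma$. If $t$ is free and $\tau$ matches $t$, then (\ref{eq:sep}) gives
$$S_t=\Sigma\cap\B(y_\tau,R).$$

Suppose that $t+1$ is free as well. The site $v(y_{\tau+1})$ belongs to $\Sigma$ and lies within $C\ell$ of $x_{t+1}$. By (\ref{eq:sep}) and (\ref{eq:record}) it must belong to $\Lambda(x_{t+1})$, so $\tau+1$ matches $t+1$. Hence a single $\tau$ determines all the cells along a run of free times.

Consider first a cycle of $\mm$ that is entirely free. Its cells are distinct. Therefore its length $n_i$ is the minimal period of the sequence $\Sigma\cap\B(y_\tau,R)$ along one of the cycles of $y$. Once that cycle is chosen, the cells are determined up to $n_i$ rotations. Taking into account the weight $1/n_i$ and the choice of level, such a cycle contributes a factor at most $2p$.

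There are at most $b$ other cycles. Their levels and lengths can be chosen in at most $(2\bar n)^b$ ways, and the set $I(w)$ in at most $\bar n^b$ ways. The cells of the blocks in $I(w)$ lie within $C\ell$ of $\Sigma$, which leaves $(C\bar n)^b$ choices. These cycles contain at most $b$ maximal runs of free times, each determined by one $\tau$.

The sum is thus at most $C_p\,(C\bar n)^{4b}$, where $C_p$ depends on $p$. This is at most $K^{5\delta b}$ for large $K$.
\end{proof}

\subsection{The Gaussian law for the traces}

Set
$$\xi_{k,n}=n^{-1/2}\,\tr(U_k^n).$$
Let $\zeta_{k,n}$ be independent standard complex Gaussian variables, so that $\E|\zeta_{k,n}|^2=1$.

\begin{thm}\label{thm:main}
For the random map (\ref{eq:model}), there are $\delta>0$ and $C_2>0$ with the following property. Let $p\ge1$. Let $\mathcal{K}\subset[K,2K]$ consist of one level, or of two levels that differ by at least $K^{3/4}$. Let $P$ be a complex polynomial of degree at most $p$, in variables indexed by $k\in\mathcal{K}$ and $C_2\log K\le n\le K^\delta$. Then, uniformly in $\mathcal{K}$ and $P$ as $K\to+\infty$,
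$$\E\,|P(\xi)|^2=\big(1+O_p(K^{-5\delta})\big)\,\E\,|P(\zeta)|^2.$$
\end{thm}

\begin{rem}
Taking $P$ to be a single variable gives (\ref{eq:ramp}). By polarization, the Theorem determines all mixed moments of the $\xi_{k,n}$ and their conjugates. For a Haar distributed unitary matrix of size $N$, these moments are exactly Gaussian as long as the total time is small compared with $N$. This is the theorem of Diaconis and Shahshahani \cite{DS}.
\end{rem}

\begin{proof}
Write $P(\xi)=\sum_\mm c_\mm\,n_\mm^{-1/2}Z_\mm$, and normalize so that $\sum|c_\mm|^2=1$. Then $\E|P(\zeta)|^2=\sum\mm!\,|c_\mm|^2\in[1,p!]$, where $\mm!$ is the product of the factorials of the multiplicities in $\mm$. Put
$$Z_\mm^{(b)}=\sum_{b(\gamma)=b}Z_\gamma,\qquad P^{(b)}=\sum_\mm c_\mm\,n_\mm^{-1/2}Z^{(b)}_\mm.$$
Thus $P(\xi)\simeq\sum_{b\ge0}P^{(b)}$.

\textit{Paths with encounters.} Let $b\ge1$. We first claim that for each monomial
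\begin{equation}\label{eq:diag}
\sum_{b(\gamma)=b}\|Z_\gamma\|^2\preceq\bar n^{\,b}K^{-\sigma b}.
\end{equation}
Fix the set $I=I(w)$; there are at most $\bar n^b$ choices. In (\ref{eq:pathint}), the factor of a free time $t$ depends only on the variables in $\B(z_t,R)$. This ball is disjoint from the corresponding balls of all other times. So the law of the integral does not change if we give each free time an independent copy of $\theta$, while keeping a common $\theta$ for the times in the blocks of $I$.

After this change, the paths that extend a given word $w$ give orthogonal terms, whose sum is $\simeq Z_w$. Now (\ref{eq:diag}) follows from Proposition \ref{prop:encounters}.

By Lemma \ref{lem:record}, the Cauchy-Schwarz inequality and Lemma \ref{lem:count},
\begin{align*}
\|P^{(b)}\|^2&\simeq\sum_\Sigma\Big\|\sum_{(\mm,\gamma)}c_\mm\,n_\mm^{-1/2}\,Q_\Sigma Z_\gamma\Big\|^2\\
&\le K^{5\delta b}\sum_\mm|c_\mm|^2\sum_{b(\gamma)=b}\|Z_\gamma\|^2\ \preceq\ K^{(7\delta-\sigma)b}.
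\end{align*}
In the first line, the inner sum is over the same pairs as in Lemma \ref{lem:count}. Since $\delta\le\sigma/40$, we conclude that
\begin{equation}\label{eq:bad}
\sum_{b\ge1}\|P^{(b)}\|=O(K^{-\sigma/4}).
\end{equation}

\textit{Paths without encounters.} If $b(\gamma)=0$, then $\gamma$ assigns a cell to every time. If no pseudo-orbit follows it, $Z_\gamma$ is negligible for all values of the parameters. Otherwise its cells have diameter $O(\ell)$ and are at least $8R$ apart, and $Z_\gamma$ lies in the range of $Q_\Sigma$ for $\Sigma=\bigcup_tS_t$. The set $\Sigma$ then determines the cells. It also determines their cyclic order, because $S_{t+1}$ is the only cell within $R$ of $\kappa_*(S_t)$.

Let $\gamma$ and $\gamma'$ be two such paths, for monomials $\mm$ and $\mm'$. It follows that $\langle Z_\gamma,Z_{\gamma'}\rangle=0$ unless $\gamma'=\gamma\circ\iota$ for a bijection $\iota:\TT_{\mm'}\to\TT_\mm$ that commutes with $t\mapsto t+1$. The bijection $\iota$ is unique.

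Fix $\iota$. Let a star indicate that the times $t\in\TT_\mm$ are given independent copies $\theta^t$ of $\theta$, and that each $t'\in\TT_{\mm'}$ is given $\theta^{\iota(t')}$. Since the cells of $\gamma$ are disjoint, $\langle Z_\gamma,Z_{\gamma\circ\iota}\rangle=\langle Z^*_\gamma,Z^*_{\gamma\circ\iota}\rangle$. Therefore
\begin{equation}\label{eq:gram}
\big\langle Z_\mm^{(0)},Z_{\mm'}^{(0)}\big\rangle\simeq\sum_\iota\ \sum_{\gamma:\ b(\gamma)=b(\gamma\circ\iota)=0}\big\langle Z^*_\gamma,Z^*_{\gamma\circ\iota}\big\rangle.
\end{equation}

Now let $\gamma$ range over \textit{all} assignments of a cell to every time. The variables $Z_\gamma^*$ are mutually orthogonal, and their sum is $\simeq Z_\mm^*$. By Corollary \ref{cor:gap}, $\|Z_\mm^*\|^2\le2^p$. By Proposition \ref{prop:encounters}, the assignments whose word has $I(w)\ne\emptyset$ contribute $O(K^{-\sigma/2})$ to $\sum\|Z^*_\gamma\|^2$. The same holds for $\mm'$. By the Cauchy-Schwarz inequality, the inner sum in (\ref{eq:gram}) is therefore
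$$\langle Z_\mm^*,Z_{\mm'}^*\rangle+O_p(K^{-\sigma/4}).$$

The scalar product $\langle Z_\mm^*,Z_{\mm'}^*\rangle$ factors over the pairs of cycles that $\iota$ identifies. If the two cycles have the same level, the factor is $\E|\tr\,\mathcal{W}|^2=1+O(N^{-1})$, by Corollary \ref{cor:gap}. If they have different levels, the factor is negligible, by Lemma \ref{lem:decoh}(ii) applied at a single time.

A bijection $\iota$ exists only if $\mm$ and $\mm'$ have the same cycle lengths. For a given $\mm$, this leaves at most $2^p$ monomials $\mm'$, each with at most $p!\,n_\mm$ bijections. The number of bijections that preserve the levels is $\mm!\,n_\mm$ if $\mm'=\mm$, and zero otherwise. Hence
$$\|P^{(0)}\|^2=\sum_\mm\mm!\,|c_\mm|^2+O_p(K^{-\sigma/4}).$$
Together with (\ref{eq:bad}), this proves the Theorem for the expectation in $\theta$. The estimate is uniform in the frozen variables, so it also holds for the full expectation.
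\end{proof}

\section{The spectrum of an individual map}\label{sec:individual}

In this section $\E$ denotes the expectation in all the variables $\theta_{j,v}$.

\subsection{Logarithmic times}

For the times not covered by Theorem \ref{thm:main}, a rough bound will suffice.

\begin{prop}\label{prop:short}
Let $C_3>0$ and $\eta>0$. For all large levels $k$ and all $1\le n\le C_3\log k$, we have $\E\,|\tr(U_k^n)|^2\le k^\eta$.
\end{prop}

\begin{proof}
Take $K=k$, and let $\epsilon$ be a free parameter again. Cut $\Z/n$ into $q$ blocks of length at most $2m_0$, with $q$ bounded independently of $k$ and $\epsilon$. Then $\tr(U_k^n)\simeq\sum_wZ_w$.

Apply the proof of Lemma \ref{lem:record} with no free times. It shows that $Z_w\simeq\sum_\Sigma Q_\Sigma Z_w$, where $|\Sigma|\le Cn$ and every cell of $w$ lies within $C\ell$ of $\Sigma$. Each such $\Sigma$ arises from at most $(Cn)^q$ words. By the trace version of Proposition \ref{prop:cluster},
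$$\E\,|\tr(U_k^n)|^2\preceq(Cn)^q\sum_w\E|Z_w|^2\preceq K^{C\epsilon q}\,\E\int_{M^q}\prod_{i\in\Z/q}\pp_i(x_i,x_{i+1})\,\dd x.$$
Condition on all the random translations except the last one. The integral becomes an average of integrals $\int\mu(x-G(x))\,\dd x$, where $G$ is a composition of $n$ maps in $\mathcal{U}$. By Lemma \ref{lem:hyp}(ii), it is at most $Cn^{2d}$. Taking $\epsilon$ small completes the proof.
\end{proof}

\subsection{Almost sure statistics}

We say that a sequence $(a_k)$ indexed by the levels has \textit{limiting distribution} $\mathcal{D}$ if the empirical distribution of $(a_k)_{k\le K}$ converges weakly to $\mathcal{D}$ as $K\to+\infty$.

Let $e^{i\vartheta_1},\ldots,e^{i\vartheta_N}$ be the eigenvalues of $U_k$. Let $F$ be a real Schwartz function, with $\widehat F(t)=\int F(x)\,e^{-itx}\,\dd x$. For $\alpha>0$ and $\vartheta\in\R$, the centered smooth counting function at scale $k^{-\alpha}$ is
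$$\mathcal{N}_k=\sum_{i=1}^N\sum_{m\in\Z}F\big(k^\alpha(\vartheta_i-\vartheta+2\pi m)\big)-\frac{k^{d-\alpha}}{2\pi}\int_\R F(x)\,\dd x.$$

\begin{thm}\label{thm:individual}
There are $\delta_0>0$ and $C_3>0$ such that each of the following statements holds for almost every map (\ref{eq:model}).
\begin{enumerate}
\item[(i)] For every $\eta>0$ and all sufficiently large $k$,
$$|\tr(U_k^n)|\le k^\eta\sqrt n\qquad\text{whenever }C_3\log k\le n\le k^{\delta_0}.$$
\item[(ii)] As $K\to+\infty$, the average of $|\tr(U_k^n)|^2$ over the levels $k\in[K,2K]$ is $(1+o(1))\,n$, uniformly for $C_3\log K\le n\le K^{\delta_0}$.
\item[(iii)] For a given sequence of integers $n_k\in[C_3\log k,k^{\delta_0}]$, defined for large $k$, the limiting distribution of $\tr(U_k^{n_k})/\sqrt{n_k}$ is the standard complex Gaussian.
\item[(iv)] For given $F$, $\vartheta$ and $\alpha\in(0,\delta_0)$, the limiting distribution of $\mathcal{N}_k$ is the centered Gaussian with variance
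\begin{equation}\label{eq:variance}
\frac1{4\pi^2}\int_\R|t|\,|\widehat F(t)|^2\,\dd t.
\end{equation}
\end{enumerate}
\end{thm}

\begin{rem}
The variance (\ref{eq:variance}) is that of the mesoscopic central limit theorem for the CUE \cite{So}. The window contains about $k^{d-\alpha}$ eigenphases, so independent eigenphases would have a variance of that order. Instead the variance is bounded, and it does not depend on the classical map.
\end{rem}

\begin{rem}
Since $s$ and $j_0$ may be taken arbitrarily large, maps with these properties accumulate at $\kappa_0$ in $\mathcal{C}^r$ for every finite $r$. The properties can fail for $\kappa_0$ itself. For a linear map of the two-torus, there are infinitely many levels at which $M_A^n$ is a scalar for some $n=O(\log k)$ \cite{BDB2}. At the multiples of such a time the trace has modulus $k$.
\end{rem}

\begin{proof}
We take $\delta_0=\delta/2$ and $C_3=2C_2$.

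By Theorem \ref{thm:main}, every moment of $\xi_{k,n}$ is bounded uniformly in $k$ and $n$. Markov's inequality and the Borel-Cantelli lemma give (i).

For the other statements, fix $\eta\in(0,1)$, and let $K_i=(1+\eta)^i$. Write $\mathrm{Av}_i$ for the average over the levels in $[K_i,K_{i+1})$. For these levels, consider linear forms
$$L_k=\sum_{C_2\log K_i\le n\le K_i^\delta}c_{k,n}\,\xi_{k,n},$$
with deterministic coefficients and $\sum_n|c_{k,n}|^2$ bounded. Let $H_k=L_k^a\,\overline{L_k}^{\,a'}$, with $a$ and $a'$ fixed.

By the polarized form of Theorem \ref{thm:main}, $\E H_k$ differs from its Gaussian value by $O(K_i^{-5\delta})$, and $\E|H_k|^2$ is bounded. If $|k-k'|\ge K_i^{3/4}$, the two-level case of the Theorem shows that $H_k$ and $H_{k'}$ have covariance $O(K_i^{-5\delta})$. The remaining pairs form a proportion $O(K_i^{-1/4})$ of all pairs, and $5\delta\le1/4$. Thus $\mathrm{Av}_iH_k$ has variance $O(K_i^{-5\delta})$, and
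\begin{equation}\label{eq:cheb}
\mathbb{P}\big(|\mathrm{Av}_iH_k-\mathrm{Av}_i\,\E H_k|>K_i^{-\delta}\big)=O(K_i^{-3\delta}).
\end{equation}

Apply (\ref{eq:cheb}) to $H_k=|\xi_{k,n}|^2$, and sum over $n$ and $i$. Almost surely $\mathrm{Av}_i|\xi_{k,n}|^2\to1$, uniformly in $n$. The interval $[K,2K]$ lies between two unions of intervals $[K_i,K_{i+1})$ whose lengths differ by $O(\eta K)$. Letting $\eta\to0$ along a sequence proves (ii).

Suppose next that $\sum_n|c_{k,n}|^2$ converges to a number $\mathcal{V}$. By (\ref{eq:cheb}), almost surely all the moments $\mathrm{Av}_iH_k$ converge to those of a complex Gaussian of variance $\mathcal{V}$. That law is determined by its moments. Letting $\eta\to0$ again, we find that it is almost surely the limiting distribution of $L_k$. Taking $L_k=\xi_{k,n_k}$ proves (iii).

For (iv), the Poisson summation formula gives
$$\mathcal{N}_k=2\,\Re\sum_{n\ge1}c_{k,n}\,\xi_{k,n},\qquad c_{k,n}=\frac{\sqrt n}{2\pi k^\alpha}\,\widehat F\Big(\frac n{k^\alpha}\Big)\,e^{-in\vartheta}.$$
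We split the sum into three ranges.

The terms with $n>k^{\delta_0}$ contribute $O(k^{-\infty})$, because $\alpha<\delta_0$ and $|\tr(U_k^n)|\le k^d$.

By Proposition \ref{prop:short}, the sum over $n<C_3\log k$ has mean square $O(k^{-\alpha})$. The averages $\mathrm{Av}_i$ of its squared modulus therefore have summable expectations, and tend to zero almost surely. So this range does not affect the limiting distribution.

The remaining range is a linear form $L_k$ as above, with
$$\mathcal{V}=\frac1{4\pi^2}\int_0^{+\infty}t\,|\widehat F(t)|^2\,\dd t.$$
Twice the real part of the corresponding complex Gaussian has variance $2\mathcal{V}$, which is (\ref{eq:variance}).
\end{proof}

\begin{thebibliography}{MHBHA}

\bibitem[AN]{AN} N. Anantharaman, S. Nonnenmacher, \textit{Half-delocalization of eigenfunctions for the Laplacian on an Anosov manifold}, Ann. Inst. Fourier \textbf{57} (2007).

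\bibitem[BO]{BO} M. Basilio de Matos, A. M. Ozorio de Almeida, \textit{Quantization of Anosov maps}, Ann. Physics \textbf{237} (1995).

\bibitem[Be]{Be} M. V. Berry, \textit{Semiclassical theory of spectral rigidity}, Proc. Roy. Soc. London Ser. A \textbf{400} (1985).

\bibitem[BGS]{BGS} O. Bohigas, M.-J. Giannoni, C. Schmit, \textit{Characterization of chaotic quantum spectra and universality of level fluctuation laws}, Phys. Rev. Lett. \textbf{52} (1984).

\bibitem[BnD]{BDB2} F. Bonechi, S. De Bi\`evre, \textit{Exponential mixing and $|\ln\hbar|$ time scales in quantized hyperbolic maps on the torus}, Comm. Math. Phys. \textbf{211} (2000).

\bibitem[BzD]{BdB} A. Bouzouina, S. De Bi\`evre, \textit{Equipartition of the eigenfunctions of quantized ergodic maps on the torus}, Comm. Math. Phys. \textbf{178} (1996).

\bibitem[CLF]{CLF} L. Charles, Y. Le Floch, \textit{Quantum propagation for Berezin-Toeplitz operators}, arXiv:2009.05279.

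\bibitem[DS]{DS} P. Diaconis, M. Shahshahani, \textit{On the eigenvalues of random matrices}, J. Appl. Probab. \textbf{31A} (1994).

\bibitem[DFGV]{DFGV} D. Dragi\v cevi\'c, G. Froyland, C. Gonz\'alez-Tokman, S. Vaienti, \textit{A spectral approach for quenched limit theorems for random hyperbolic dynamical systems}, Trans. Amer. Math. Soc. \textbf{373} (2020); arXiv:1812.07340.

\bibitem[DJ]{DJ} S. Dyatlov, M. J\'ez\'equel, \textit{Semiclassical measures for higher-dimensional quantum cat maps}, Ann. Henri Poincar\'e \textbf{25} (2024).

\bibitem[EY]{EY} L. Erd\H{o}s, H.-T. Yau, \textit{Linear Boltzmann equation as the weak coupling limit of a random Schr\"odinger equation}, Comm. Pure Appl. Math. \textbf{53} (2000).

\bibitem[FNW]{FNW} A. Fannjiang, S. Nonnenmacher, L. Wo\l owski, \textit{Relaxation time of quantized toral maps}, Ann. Henri Poincar\'e \textbf{7} (2006).

\bibitem[F]{F} F. Faure, \textit{Semi-classical formula beyond the Ehrenfest time in quantum chaos. (I) Trace formula}, Ann. Inst. Fourier \textbf{57} (2007).

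\bibitem[GL]{GL} S. Gou\"ezel, C. Liverani, \textit{Banach spaces adapted to Anosov systems}, Ergodic Theory Dynam. Systems \textbf{26} (2006).

\bibitem[GO]{GO} B. Gutkin, V. Al. Osipov, \textit{Clustering of periodic orbits in chaotic systems}, Nonlinearity \textbf{26} (2013).

\bibitem[H]{H} W. Hoeffding, \textit{A class of statistics with asymptotically normal distribution}, Ann. Math. Statist. \textbf{19} (1948).

\bibitem[IV]{IV} M. Ingremeau, M. Vogel, \textit{Emergence of Gaussian fields in noisy quantum chaotic dynamics}, arXiv preprint (2023).

\bibitem[K]{K} J. P. Keating, \textit{The cat maps: quantum mechanics and classical motion}, Nonlinearity \textbf{4} (1991).

\bibitem[KS]{KS} T. Kottos, U. Smilansky, \textit{Periodic orbit theory and spectral statistics for quantum graphs}, Ann. Physics \textbf{274} (1999).

\bibitem[M]{M} J. Moy, \textit{Smooth spectral statistics of random perturbations of Schr\"odinger operators near Anosov energy levels}, arXiv:2610.09869.

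\bibitem[MHBHA]{MHBHA} S. M\"uller, S. Heusler, P. Braun, F. Haake, A. Altland, \textit{Semiclassical foundation of universality in quantum chaos}, Phys. Rev. Lett. \textbf{93} (2004).

\bibitem[Na]{Na} F. Naud, \textit{Random covers of compact surfaces and smooth linear spectral statistics}, arXiv preprint (2022).

\bibitem[P]{P} R. Paoletti, \textit{Local scaling asymptotics in phase space and time in Berezin-Toeplitz quantization}, arXiv preprint (2013).

\bibitem[R]{R} Z. Rudnick, \textit{GOE statistics on the moduli space of surfaces of large genus}, Geom. Funct. Anal. \textbf{33} (2023).

\bibitem[SR]{SR} M. Sieber, K. Richter, \textit{Correlations between periodic orbits and their r\^ole in spectral statistics}, Physica Scripta \textbf{T90} (2001).

\bibitem[So]{So} A. Soshnikov, \textit{The central limit theorem for local linear statistics in classical compact groups and related combinatorial identities}, Ann. Probab. \textbf{28} (2000).

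\bibitem[T]{T} D. Tataru, \textit{Phase space transforms and microlocal analysis}, in Phase space analysis of partial differential equations, Vol. II, Scuola Norm. Sup., Pisa (2004).

\bibitem[Z]{Z} S. Zelditch, \textit{Index and dynamics of quantized contact transformations}, Ann. Inst. Fourier \textbf{47} (1997).

\bibitem[Zh]{Zh} M. Zhandry, \textit{How to record quantum queries, and applications to quantum indifferentiability}, CRYPTO 2019.

\end{thebibliography}

\end{document}
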